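\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Definition}{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\def\ZZ{{\mathbf Z}}
\def\RR{{\mathbf R}}
\def\O{{\mathcal O}}
\def\sph{{\bf S}^3}
\def\sgn{\operatorname{sgn}}

\begin{document}

\title{The intrinsic symmetry groups of links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The isotopies of a link in the $3$-sphere to itself induce a group of permutations and reversals of its components. We determine all the groups that arise in this way, which solves the orientation-preserving case of a problem of Fox and Whitten.
\end{abstract}

\section{Introduction}

By geometrization, a finite group of orientation-preserving diffeomorphisms of $\sph$ is conjugate to a subgroup of $SO(4)$ (see \cite{BLP} and \cite{DL}). This applies to the symmetry group $\pi_0\operatorname{Diff}^+(\sph,L)$ of a hyperbolic link $L$, which is finite and is realized by a group action. Paoluzzi and Porti \cite{PP} proved that every finite subgroup of $SO(4)$ is such a symmetry group, whereas the isometry group of the complement can be any finite group. Their links have many components, and they asked how many are needed.

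Behind this lies an older question, about the action of the symmetries on the components. Except in Section~\ref{s:mirror}, all diffeomorphisms preserve the orientation of $\sph$. For a finite set $X$ let $W_X=\{\pm1\}^X\rtimes\operatorname{Sym}(X)$ be the group of signed permutations. An element $a\in W_X$ sends the letter $x$ to $a(x)$ with a sign $s_x(a)$. We consider subgroups up to renaming and reorienting the letters.

\begin{Definition}
Let $L$ be an oriented link with set of components $X$. Its \emph{intrinsic symmetry group} $I(L)$ is the image of $\operatorname{Diff}^+(\sph,L)$ in $W_X$.
\end{Definition}

Thus $I(L)$ consists of the relabellings and reversals that an isotopy can achieve. These groups, with mirror images allowed as well, were introduced in 1969 by Whitten \cite{Wh}, following Fox. The basic problem is: \emph{Which groups of signed permutations are intrinsic symmetry groups of links?}

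The answer involves one operation. A \emph{graded group} on $Y$ is a subgroup of $\{\pm1\}\times W_Y$, and $\chi$ denotes its first coordinate. Let $A\subset W_X$, and for each $x\in X$ let $B_x$ be a graded group on a set $Y_x$, depending only on the $A$-orbit of $x$. The \emph{substitution} $A[B_x]$ is the group of all signed permutations of $\bigsqcup_x\{x\}\times Y_x$ of the form
$$
(x,y)\longmapsto s_y(b_x)\cdot\big(a(x),b_x(y)\big),
\qquad a\in A,\quad b_x\in B_x,\quad \chi(b_x)=s_x(a).
$$
If $A$ is graded, we grade $A[B_x]$ by $\chi(a)$.

An \emph{axis} of a finite group $G\subset SO(4)$ is a circle fixed pointwise by a non-trivial element. We use the following groups.
\begin{itemize}
\item A \emph{spherical group} is the group induced by a finite $G\subset SO(4)$ on an invariant link with at least one component that is not an axis.
\item Let $\Lambda$ be a hyperbolic link all of whose components are axes of its symmetry group. An \emph{axial group} is the subgroup of $I(\Lambda)$ preserving each class of some partition of the components.
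\item A \emph{toral group} is the graded group induced on $P\neq\emptyset$ by a finite $G\subset SO(4)$ that preserves a link $r\cup P$ and its unknotted component $r$. The grading is the sign on $r$.
\item $\Pi_k=\{\pm1\}\times S_k$ is the graded group on $k$ letters in which all the signs are equal to $\chi$.
\end{itemize}
The \emph{towers} form the smallest class of graded groups that contains $\Pi_1$ and contains $A[B_x]$ whenever $A$ is toral or some $\Pi_k$ and the $B_x$ are towers. We prove:

\begin{Theorem}\label{main}
A group of signed permutations is the intrinsic symmetry group of a non-split link if and only if it has the form $A[B_x]$, where $A$ is spherical or axial and the $B_x$ are towers. The intrinsic symmetry groups of arbitrary links are the products $\prod_i H_i\wr S_{k_i}$ with each $H_i$ of this form.
\end{Theorem}

Proposition~\ref{orbits} below lists the possible orbits of components for each $G\subset SO(4)$. The links in the second item are made of great circles. Examples are the dihedral covers of hyperbolic two-bridge knots studied by Walsh \cite{Wa}.

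Several restrictions were known. Flapan, Naimi, Pommersheim and Tamvakis \cite{FNPT} restricted the composition factors of the analogous groups for spatial graphs. Livingston \cite{Li} found the first subgroups of $S_n$ that no link induces on its components, namely the alternating groups $A_n$ with $n\ge6$. Our proof of necessity starts, as these papers do, from the JSJ decomposition, in the form given by Budney \cite{Bu}. Theorem~\ref{main} has the following consequences.

\begin{Corollary}\label{cor}
\begin{enumerate}
\item The primitive permutation groups induced by groups $I(L)$ on the components are exactly the symmetric groups, the cyclic and dihedral groups of prime degree, $A_4$ of degree $4$, and $A_5$ of degrees $6$ and $10$. In particular $A_n\subset S_n$ occurs if and only if $n\le4$.
\item The subgroup of $W_3$ defined by $s_1s_2s_3=1$ does not occur.
\item At most $n^{O(n)}$ subgroups of $W_n$ occur, out of at least $2^{\lfloor n^2/4\rfloor}$.
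\end{enumerate}
\end{Corollary}

The difficulty in realizing a given group is that no component may be added, either to make the link hyperbolic or to destroy unwanted symmetries. The next result overcomes it.

\begin{Theorem}\label{hyp}
Let $G\subset SO(4)$ be finite, let $\Lambda$ be a $G$-invariant link, and let $y$ be a component that is not an axis. By changing only the components in the orbit of $y$, one obtains infinitely many inequivalent $G$-invariant hyperbolic links whose symmetry group is exactly $G$, acting on the oriented components as it does for $\Lambda$.
\end{Theorem}

We borrow two ideas from \cite{PP}: applying Myers' theorem \cite{My} in fundamental domains, and inserting an asymmetric piece that every symmetry must recognize. Here the piece is a tangle, recognized by the Bonahon--Siebenmann decomposition. Kawauchi's imitations \cite{Ka} give related rigidity results for branched covers.

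When mirror images are allowed, one obtains a subgroup of $\{\pm1\}\times W_n$. For $n=2$ there are $27$ conjugacy classes of subgroups. Prime non-split examples for $21$ of them are given in \cite{CCMP}, and the realization problem is discussed further in \cite{Li}. In contrast with Corollary~\ref{cor}(2), we have:

\begin{Theorem}\label{two}
Every subgroup of $\{\pm1\}\times W_2$ is the image of $\operatorname{Diff}(\sph,L)$ for some two-component link $L$.
\end{Theorem}

Theorem~\ref{hyp} is proved in Sections~\ref{s:constr} and \ref{s:nomore}, and Theorem~\ref{main} in Sections~\ref{s:splice} and \ref{s:nec}. We first describe invariant links.

\begin{Proposition}\label{orbits}
Let $G\subset SO(4)$ be finite. The actions of $G$ on the oriented components of invariant links are exactly those made of:
\begin{enumerate}
\item an invariant family of pairwise disjoint axes;
\item any number of orbits whose stabilizer is a cyclic subgroup preserving the orientation of the component;
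\item any number of orbits whose stabilizer is generated by two half-turns $s,t$, possibly equal, that reverse the component. The axes of $s$ and $t$ must have pointwise stabilizers of order two and must not belong to the family in (1).
\end{enumerate}
\end{Proposition}

\begin{proof}
The stabilizer of a component $y$ that is not an axis acts faithfully on $y$. So it is a cyclic group of rotations of $y$, or it is generated by two reflections $s,t$ of $y$. The stabilizer of a point of $y$ preserves $y$, hence has order at most two. Since the axes of $s$ and $t$ meet $y$, the conditions in (3) follow.

Conversely, the set of points with trivial stabilizer is connected. For (2), take a generic path in it from a point $p$ to $gp$, where $g$ generates the subgroup. For (3), take a generic path from the axis of $s$ to that of $t$, orthogonal to both. The translates of these paths form the required orbits.
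\end{proof}

Together with Theorem~\ref{hyp}, this gives the possible numbers of components of a hyperbolic link with symmetry group $G$ that is not a union of axes, which is the question of \cite{PP} for symmetries. For instance, $A_5$ is the symmetry group of a hyperbolic link with $n\ge1$ components if and only if $n=6a+10b+15c$ with $a,b,c\ge0$. For sufficiency, use the three dihedral subgroups of $A_5\subset SO(3)$. Necessity follows from a fact that we shall use again:
\begin{itemize}
\item[$(*)$] In the stabilizer of a component, the elements preserving its orientation form an abelian group, and the other elements act on this group by inversion.
\end{itemize}
Indeed, the stabilizer acts faithfully on the peripheral torus, by maps $v\mapsto\pm v+c$.

For three or more components we do not classify the groups that include mirror images. Reflections allow components lying in a mirror, to which our construction does not apply.

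\section{Construction of the hyperbolic links}
\label{s:constr}

A compact connected orientable $3$-manifold with non-empty boundary is \emph{excellent} if it is irreducible, boundary-irreducible, atoroidal, anannular and not a ball. By Thurston's hyperbolization theorem \cite{Th}, finite covers of excellent manifolds are excellent. We use two results of Myers \cite[Theorem 1.1 and Lemma 2.1]{My}.
\begin{itemize}
\item[(M1)] In a compact connected orientable $3$-manifold, a non-empty proper $1$-manifold meeting each boundary sphere at least twice is homotopic, relative to its boundary, to one with excellent exterior.
\item[(M2)] Suppose that a connected $3$-manifold is cut into excellent pieces by a proper surface $F$ whose components have negative Euler characteristic. If the copies of $F$ and their complement in the boundary of the pieces are incompressible, then the manifold is excellent.
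\end{itemize}
The incompressibility in (M2) is automatic if no component of the complement is a disc, since $\partial F$ is then essential in the boundary of the pieces.

Let $G$, $\Lambda$ and $y$ be as in Theorem~\ref{hyp}.

\begin{Lemma}\label{excellent}
After an equivariant homotopy of $G\cdot y$, there is a ball $B$ with $|G|$ disjoint translates, meeting $\Lambda$ in two arcs of $G\cdot y$, such that the exterior $M$ of $\Lambda\cup G\cdot B$ is excellent.
\end{Lemma}

\begin{proof}
Choose a finite union $Q\subset\sph$ of free orbits, contained in no closed hemisphere. The facets of the polytope
$$\{v\in\RR^4:\ \langle v,q\rangle\le1\text{ for all }q\in Q\}$$
project radially onto the Voronoi cells of $Q$, which $G$ permutes freely. Finitely many points of $G\cdot y$ have non-trivial stabilizer, always of order two. By placing points of $Q$ very near them, we arrange that at each of these points the link crosses the interior of a $2$-face transversally.

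The boundary of a polytope is shellable \cite{BM}. So we can order the cells $C_1,\dots,C_k$ in such a way that $C_j$ meets $C_1\cup\dots\cup C_{j-1}$ in a disc for $1<j<k$, and in $\partial C_k$ for $j=k$.

Let $V'\subset V$ be thin invariant tubular neighbourhoods of $\Lambda\setminus G\cdot y$, with $\partial V$ transverse to the cell structure. Take $B$ inside a cell and away from $V$. We cut the complement of $V'\cup G\cdot B$ into \emph{blocks}.

Outside $V$, the blocks are the components of the sets $C_j\setminus\operatorname{int}(V\cup G\cdot B)$. Consider next a collar $T^2\times I$ between $\partial V'$ and $\partial V$. Let $H$ be its stabilizer and $H_+\subset H$ the subgroup of translations. If $H=H_+$, the collar is a block. Otherwise $H/H_+$ acts on $T^2/H_+$ with four fixed points. Two parallel invariant curves through these points cut the torus into two annuli, which are exchanged. Their preimages cut the collar into solid tori, and these are blocks. In all cases the stabilizer of a block acts freely on it.

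The faces of the cells, the tori $\partial V$ and the cutting annuli divide one another into finitely many regions. The points outside $V'$ with trivial stabilizer form a connected set. Hence we can homotope $G\cdot y$ equivariantly so that it meets $B$ in two arcs and crosses each region transversally at least three times. For one block in each orbit, apply (M1) in the quotient by its stabilizer, lift the result, and transport it by $G$. The exterior of the link in each block is now excellent.

Glue the blocks of each collar together. Then add the blocks in $C_1$, those in $C_2$, and so on. By the choice of the order and by transversality, every step glues two manifolds along a surface $F$. Each component of $F$ has at least three punctures. Each component of its complement in the boundary is a union of punctured surfaces, annuli and tori, and is not a disc. Applying (M2) to each component at each step, we find that $M$ is excellent.
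\end{proof}

We regard tangles and links also as orbifolds with cone angle $\pi$ along the strands.

\begin{Lemma}\label{tangle}
There are infinitely many tangles $(B,T)$, each consisting of two arcs, whose orbifolds are hyperbolic of finite volume and have no non-trivial orientation-preserving periodic diffeomorphism.
\end{Lemma}

\begin{proof}
The double of the regular ideal octahedron is a hyperbolic orbifold. Its underlying space is $\sph$ minus six points, and its singular set consists of the twelve edges, with angle $\pi$. Fill five of the cusps with rational tangles. Each pairing of four endpoints is realized by arbitrarily long slopes, so we may choose pairings that follow an Eulerian circuit of the octahedron. The result is then a tangle of two arcs.

By the hyperbolic Dehn filling theorem (see \cite{DM}), it is hyperbolic for long slopes. Choosing the slopes one after another, we arrange that the five cores lift to the five shortest geodesics of the double branched cover, with distinct and arbitrarily small lengths. This gives infinitely many tangles.

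A periodic diffeomorphism is conjugate to an isometry, by the orbifold theorem and Mostow rigidity. An isometry preserves each core, hence each of the twelve edges. It therefore fixes the four cone points of a cross-section of the remaining cusp, and is the identity.
\end{proof}

Replace the arcs of $\Lambda$ in $B$ by such a tangle $T$, joining the same pairs of endpoints, and do the same equivariantly in the translates of $B$. We obtain a $G$-invariant link $\Lambda'$. The action on oriented components is unchanged, and so are the components outside $G\cdot y$.

\section{Showing that there are no other symmetries}
\label{s:nomore}Let $\O$ be the orbifold of $\Lambda'$, and let $\O_0$ be its part outside $G\cdot B$, which does not depend on $T$.

Since $M$ is irreducible and anannular, $\O_0$ is irreducible. Its boundary is incompressible. Indeed, an essential curve on a boundary sphere has two cone points on each side, so by parity a compressing disc would miss the link and would compress $\partial M$. It follows that $\O$ is irreducible, so $\Lambda'$ is non-split and prime. It also follows that the $|G|$ copies of $(B,T)$ are pieces of the characteristic toric splitting of $\O$ \cite{BS}. The other pieces are those of $\O_0$, and we choose $T$ different from all of them.

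\begin{Lemma}
The link $\Lambda'$ is hyperbolic.
\end{Lemma}

\begin{proof}
The exterior is irreducible. It is not Seifert fibred, because the double branched cover has a hyperbolic piece. By \cite{Th}, it suffices to prove that an incompressible torus $Z$ in the exterior is peripheral. Let $F$ be the union of the four-punctured spheres $g\,\partial B$, and make $Z\cap F$ minimal. If $Z\subset M$ we are done. We claim that otherwise $Z$ has a compressing disc in $\sph$ meeting $\Lambda'$ once.

If $Z$ lies in a translate of $B$, it compresses in the hyperbolic orbifold $(B,T)$, which proves the claim. If $Z$ meets $F$, then $Z\cap M$ consists of incompressible annuli. Each is parallel to an annulus of $\partial M$, which by minimality is not contained in $F$. Hence all the curves of $Z\cap F$ are meridians, and an innermost one bounds the required disc.

We conclude as in \cite{Me}. Compression along the disc gives a sphere meeting $\Lambda'$ twice, and one of its sides is a ball with an unknotted arc. Depending on the side, $Z$ is either peripheral or compressible in the exterior.
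\end{proof}

\noindent\emph{Proof of Theorem~\ref{hyp}.}
The symmetry group of $\Lambda'$ is realized by a finite group $S$ acting on $\O$, and the characteristic splitting can be isotoped to be $S$-invariant \cite{BS, MS}. Then $S$ permutes the $|G|$ pieces diffeomorphic to $(B,T)$. By Lemma~\ref{tangle} it does so freely, whence $|S|\le|G|$. On the other hand, $G$ permutes the isotopy classes of these pieces freely, so it injects into the symmetry group. The two groups therefore coincide. Different tangles $T$ give inequivalent links. \qed

\section{Splicing the links together}
\label{s:splice}

A \emph{rooted link} $r\cup P$ is a link with a distinguished component $r$. Its \emph{graded group} is the group induced on $P$ by the diffeomorphisms preserving $r$, graded by the sign on $r$.

Let $L$ be a non-split link. Let $N$ be a JSJ piece of its exterior, or a product neighbourhood of a JSJ torus. Each boundary torus $T_x$ of $N$ bounds a submanifold $Z_x\subset\sph$ on the side away from $N$. Let $m_x$ be the slope on $T_x$ that is null-homologous in $Z_x$, and let $l_x$ be the slope that is null-homologous on the other side. They form a basis. We recall the following facts from \cite{Bu}.
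\begin{itemize}
\item Filling $N$ along all the $m_x$ gives $\sph$. The cores $x$ form a link $\Lambda_N$ with longitudes $l_x$. The components for which $Z_x$ is not a solid torus form an unlink.
\item Filling $Z_x$ along $l_x$ gives $\sph$. With the core $r_x$ as root, we get a non-split rooted link $L_x=r_x\cup(L\cap Z_x)$.
\end{itemize}
We call $x$ \emph{idle} if $L\cap Z_x=\emptyset$. The idle components form an unlink, since their tori are incompressible in $Z_x$. An orientation of $x$ orients $m_x$, and hence $r_x$. Let $B_x$ be the graded group of $L_x$.

\begin{Lemma}\label{formula}
Partition the components of $\Lambda_N$ according to the equivalence class of $L_x$. Orient them so that, within each class, the equivalences can be chosen to respect the orientations of the roots. Let $A\subset I(\Lambda_N)$ be the subgroup preserving each class. Then the diffeomorphisms of $(\sph,L)$ that preserve $N$ induce the group $A[B_x]$.

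The same holds for graded groups when $L$ has a root adjacent to $N$. In that case the root forms a class by itself and provides the grading.
\end{Lemma}

\begin{proof}
Identify the oriented rooted links within each class. A diffeomorphism preserving $N$ sends $(m_x,l_x)$ to $s_x\cdot(m_{x'},l_{x'})$ for some $x'$ and some sign $s_x$. It thus gives an element $a\in A$ and elements $b_x\in B_x$ with $\chi(b_x)=s_x(a)$.

Conversely, such elements are represented by diffeomorphisms of $N$ and between the $Z_x$ that agree on the homology of the tori. After an isotopy in a collar they agree on the tori, and they can be glued.
\end{proof}

To splice a rooted link into an arbitrary component and remain in $\sph$, we need its root to be unknotted.

\begin{Lemma}\label{root}
Let a finite group $G\subset SO(4)$ preserve a link $r\cup P$, with $P\ne\emptyset$, and its component $r$. Then the graded group induced on $P$ is toral. Moreover, it is induced by an action for which $r$ is unknotted and some component of $P$ is not an axis.
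\end{Lemma}

\begin{proof}
Let $G_+$ be the kernel of $\chi$. Suppose first that every component $z$ of $P$ is an axis. A rotation about $z$ acts freely on $r$, so it lies in $G_+$. By $(*)$ it generates a normal subgroup, and thus $G$ preserves $z$. The linking number of $r$ and $z$ is prime to the order of the rotation, hence non-zero. So the sign on $z$ is $\chi$. The same graded group is induced by the trivial group, or by a half-turn reversing all the components of an unlink.

We may now assume that $P$ has a component that is not an axis, and that $r$ is knotted. Then $G$ acts faithfully on $r$. Hence $G_+=\langle g\rangle$ is cyclic and the other elements are half-turns.

There is an invariant plane in $\RR^4$ on which $G$ acts with determinant $\chi$. If $g$ has order at least three, take an irreducible summand on which $g^2\ne1$. If $G=G_+$ has order at most two, take a plane in an eigenspace. If $G=\langle s\rangle$ with $s\notin G_+$, take the span of a fixed vector and a negated vector. If $G=\{1,g,s,sg\}$, take the span of two vectors negated by $g$, one fixed by $s$ and one fixed by $sg$.

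This plane and its orthogonal complement give two invariant great circles with sign $\chi$. Their pointwise stabilizers are subgroups of the cyclic group $G_+$ with trivial intersection. So one of the circles, say $C$, has a pointwise stabilizer of order $d\ne2$.

If $d\ge3$, a component meeting $C$ is equal to $C$. Either $C$ misses the link, and we replace $r$ by $C$, or $C\subset P$, and we exchange the roles of $r$ and $C$.

If $d=1$, the only axes meeting $C$ are those of elements outside $G_+$. They meet $r$, so they are not components of $P$. We can slide $C$ slightly along them and perturb it equivariantly until it misses $P$. It then replaces $r$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{main}: the groups occur.}
By Lemma~\ref{root} and Theorem~\ref{hyp}, every toral group, and in particular $\Pi_1$, is the graded group of infinitely many hyperbolic links with unknotted root. For $k\ge2$, the group $\Pi_k$ is the graded group of an unknot $r$ together with $k$ of its meridians.

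We claim that every tower is the graded group of infinitely many non-split links with unknotted root, in which the JSJ piece adjacent to the root is hyperbolic. Assume this for the $B_x$ and consider $A[B_x]$. Realize $A$ by a rooted link $\Lambda$ as above. Realize the $B_x$ by rooted links $L_x$, equal along each orbit and inequivalent for different orbits.

Replace a tubular neighbourhood of each non-root component $x$ by the exterior of $r_x$, exchanging meridian and longitude. This exterior is a solid torus, so we obtain a link in $\sph$ whose root is still unknotted. The gluing tori are incompressible and have a hyperbolic piece on one side. Hence the link is non-split and the exterior of $\Lambda$ is its JSJ piece adjacent to the root. By Lemma~\ref{formula}, its graded group is $A[B_x]$. Splicing this link into the infinitely many hyperbolic realizations of $\Pi_1$ does not change the group, and proves the claim.

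Now let $A$ be spherical or axial. By Theorem~\ref{hyp} in the first case, and by definition in the second, there is a hyperbolic link $\Lambda$ such that $A$ is the subgroup of $I(\Lambda)$ preserving each $A$-orbit. Splice in realizations of the $B_x$ as before, choosing all the hyperbolic links used in them to be different from $\Lambda$. Since $\Lambda_N$ is an invariant of a piece $N$, every diffeomorphism of the resulting link $L$ preserves the exterior of $\Lambda$ up to isotopy. Lemma~\ref{formula} gives $I(L)=A[B_x]$, for infinitely many non-split links $L$.

Finally, let $L$ be the split union of $k_i$ copies of $L_i$, where the $L_i$ are non-split and pairwise inequivalent. A diffeomorphism permutes the non-split parts. Conversely, these parts can be moved independently in disjoint balls. Hence $I(L)=\prod_i I(L_i)\wr S_{k_i}$. So all the products in the theorem occur, and its second assertion is reduced to the first. \qed

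\section{Showing that there are no other groups}
\label{s:nec}

We keep the notation of Lemma~\ref{formula}, in both the rooted and the unrooted case. The exteriors of the unknot and of the Hopf link will be treated separately.

\begin{Lemma}\label{seifert}
Let $N$ be a Seifert piece other than a solid torus or $T^2\times I$. Then the group in Lemma~\ref{formula} has the form $A_0\big[\Pi_{k_c}[B_c]\big]$. Here each $B_c$ is the graded group of a non-idle component, and $A_0$ is spherical, or toral in the rooted case.
\end{Lemma}

\begin{proof}
Since $\sph$ contains neither Klein bottles nor non-separating tori, the base of $N$ is planar and the fibration is unique up to isotopy. Orient the fibre $h$ and write $h=p_xm_x+q_xl_x$ on $T_x$. For this proof, orient $x$ so that the first non-zero entry of $(p_x,q_x)$ is positive. A diffeomorphism of $(\sph,\Lambda_N)$ multiplies $h$ by a sign $\delta$. It therefore preserves the pairs $(p_x,q_x)$ and has $s_x=\delta$ for all $x$.

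Conversely, suppose that $(p_x,q_x)=(p_{x'},q_{x'})$. The map $T_x\to T_{x'}$ matching the two bases preserves $h$. This map and its inverse extend to a diffeomorphism of $N$ that is the identity on the other boundary tori. To obtain it, exchange the two holes of the base by a half twist, and correct by twisting along a vertical annulus joining them.

Colour each non-root component $x$ by the pair $(p_x,q_x)$ and by the class of $L_x$ with its oriented root. Let $k_c$ be the number of components of colour $c$. By the above, the diffeomorphisms of $(\sph,L)$ with $\delta=1$ induce exactly the product, over the non-idle colours, of the kernels of $\chi$ in the groups $\Pi_{k_c}[B_c]$. If there is no other diffeomorphism, take $A_0$ trivial.

A diffeomorphism with $\delta=-1$ sends each colour $c$ to the colour $\bar c$ obtained by reversing the root. If there is one, let $A_0$ be the group of order two that reverses the letters $c=\bar c$ and exchanges the others in pairs. Identify the links of colours $c\ne\bar c$ by an equivalence reversing the root. Then $A_0\big[\Pi_{k_c}[B_c]\big]$ contains the above product with index two, and contains the element induced by this diffeomorphism. So it is the required group. The group $A_0$ is induced by a half-turn, by Proposition~\ref{orbits}.
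\end{proof}

If $N$ is hyperbolic, let $G\subset SO(4)$ be the group of those symmetries of $\Lambda_N$ that come from diffeomorphisms of $(\sph,L)$. They are required to preserve the root if there is one. By Lemma~\ref{formula}, the induced group is $A_G[B_x]$, where $A_G$ is the image of $G$ on the components that are neither idle nor the root.

\begin{Lemma}\label{towers}
The graded group of a non-split rooted link $r\cup P$ with $P\neq\emptyset$ is a tower.
\end{Lemma}

\begin{proof}
For the Hopf link the group is $\Pi_1$. Otherwise we use induction on the number of JSJ pieces, counting none for the Hopf link. The piece $N$ adjacent to the root is preserved up to isotopy, and the links $L_x$ have fewer pieces. If $N$ is Seifert, apply Lemma~\ref{seifert}. If it is hyperbolic, $A_G$ is toral by Lemma~\ref{root}.
\end{proof}

\begin{Lemma}\label{noidle}
In the unrooted case, suppose that $N$ is hyperbolic and that all the non-idle components of $\Lambda_N$ are axes of $G$. Then there is no idle component.
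\end{Lemma}

\begin{proof}
Otherwise the idle components form a non-empty invariant unlink. By the equivariant loop theorem \cite{MY}, its exterior has a compressing disc $D$ such that each $gD$ is equal to $D$ or disjoint from it.

If a non-idle component $z$ meets $D$, a rotation about $z$ preserves $D$. Its fixed set $z\cap D$ misses $\partial D$, so it acts on $D$ as a non-trivial rotation, and $z$ is transverse to $D$. All the rotations in a finite group acting on a disc have the same centre. Thus $D$ meets the non-idle components in at most one point altogether. This gives a compressing disc in $N$, or an incompressible annulus joining two different boundary tori. Both contradict hyperbolicity.
\end{proof}

\noindent\emph{End of the proof of Theorem~\ref{main}.}
The group of the unknot is spherical. The group of the Hopf link is induced by $\ZZ/2\times\ZZ/2\subset SO(3)$ on an orbit of type (3) in Proposition~\ref{orbits}, with $s=t$. So it is spherical, and so are its subgroups.

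Let $L$ be any other non-split link. Its JSJ graph is a finite tree, whose centre is preserved by all diffeomorphisms. Take for $N$ the central piece, or a neighbourhood of the central torus. Lemma~\ref{formula} then computes the whole of $I(L)$, and the $B_x$ of the non-idle components are towers by Lemma~\ref{towers}.

If $N=T^2\times I$, then $\Lambda_N$ is the Hopf link and we are done. If $N$ is another Seifert manifold, we use Lemma~\ref{seifert}. If $N$ is hyperbolic, then $A_G$ is spherical unless all the non-idle components are axes. In that case, Lemma~\ref{noidle} shows that all the components of $\Lambda_N$ are axes, so the group $A$ of Lemma~\ref{formula} is axial. \qed

\section{Reading off the consequences}

\noindent\emph{Proof of Corollary~\ref{cor}.}
(1) Suppose that $I(L)$ is primitive on $n\ge2$ components. If $L$ is split, its non-split parts are equivalent knots, and we get $S_n$. Otherwise, in each substitution the sets $\{x\}\times Y_x$ form a system of imprimitivity. A substitution with $|X|=1$ either leaves the signed permutations unchanged or passes to the kernel of $\chi$. Therefore $I(L)=A[B]$, where $B$ acts on one letter. Here $A$ is $\Pi_n$, its subgroup $S_n$, or the image of a finite subgroup of $SO(4)$ on an invariant link.

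It remains to study the primitive image $Q$ of a finite $G\subset SO(4)$ on an invariant link. All primitive groups of degree at most four are in the list, so let $n\ge5$. If $-1$ lies in $G$, its image is central of order at most two, hence trivial. So we may replace $G$ by its image in $SO(3)\times SO(3)$. Let $N_1$ and $N_2$ be its intersections with the two factors.

If some $N_i$ acts trivially, $Q$ is a quotient of a finite subgroup of $SO(3)$. It is then cyclic or dihedral of prime degree, or it is $A_5$ of degree $5$, $6$ or $10$. In degree $5$ the stabilizer $A_4$ contradicts $(*)$.

Otherwise the images of $N_1$ and $N_2$ are commuting transitive normal subgroups. So they are regular, and minimal normal. If they are non-abelian, they are copies of $A_5$, and the stabilizer contains $A_5$, contradicting $(*)$. If they are abelian, they are cyclic of prime order $n\ge5$. Then $N_1$ is cyclic and $G$ acts on it by $\pm1$, so $Q$ is cyclic or dihedral.

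Conversely, the unlink gives $S_n$. The other groups in the list come from subgroups of $SO(3)$, by Proposition~\ref{orbits} and Theorem~\ref{hyp}.

(2) This group is primitive on the letters and contains $h=(-1,-1,1)$, but it contains no reversal of a single letter. So the link would be non-split, and in the expression $A[B]$ above we would have $B=\Pi_1$ and $A\not\subset\Pi_3$. The group would thus be induced by a finite subgroup of $SO(4)$. Now $h$ reverses the first letter and does not commute with the transposition $(2\,3)$, which preserves that letter with its orientation. This contradicts $(*)$.

(3) Combine consecutive substitutions with $|X|=1$ into one, given by one of the five subgroups of $\{\pm1\}^2$. The expression for $I(L)$ is then a tree of groups with $O(n)$ letters in total. Finite subgroups of $SO(3)$ have two generators, so those of $SO(4)$ have five. Hence there are $k^{O(k)}$ choices for a group on $k\ge2$ letters in the tree, and $n^{O(n)}$ choices in all. On the other hand, $\{\pm1\}^n$ alone has at least $2^{\lfloor n^2/4\rfloor}$ subgroups. \qed

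\section{Allowing mirror images for two components}
\label{s:mirror}

\noindent\emph{Proof of Theorem~\ref{two}.}
Write $\varepsilon$ for the sign on the orientation of $\sph$. Let $G\subset O(4)$ be generated by the reflections $\rho_i$ changing the sign of $x_i$, for $i=1,2,3$, and by the map $(x_1,x_2,x_3,x_4)\mapsto(x_1,x_3,x_2,-x_4)$. It preserves the union of the circles
$$
K_1=\{x_3=0,\ x_4=\tfrac12\},\qquad K_2=\{x_2=0,\ x_4=-\tfrac12\}.
$$
The values of $(\varepsilon,s_1,s_2)$ on $\rho_1$, $\rho_2$ and $\rho_3$ are $(-,-,-)$, $(-,-,+)$ and $(-,+,-)$, and the last generator exchanges the circles. So $G$ maps isomorphically onto $\{\pm1\}\times W_2$. Let $H$ be a subgroup.

Suppose first that $H$ contains neither $\rho_2$ nor $\rho_3$. Then generic points of $K_1$ and $K_2$ have trivial stabilizer in $H$, and the only possible mirror is $x_1=0$. Join three small meridian discs in $\{x_1>0\}$ by thin generic bands. We obtain a disc with disjoint $H$-translates, whose boundary $u$ has linking numbers $1$ and $2$ with $K_1$ and $K_2$. The link $K_1\cup K_2\cup H\cdot u$ is non-split, and $H\cdot u$ is an unlink.

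Trotter's pretzel knots \cite{Tr} include infinitely many hyperbolic knots that are non-invertible and have non-zero signature. Choose one, $J$, whose exterior is not a JSJ piece for this link. Splice the exterior of $J$ along $u$, and equivariantly along its translates. The result is a two-component link $L$ in $\sph$ on which $H$ acts.

Up to isotopy, every diffeomorphism of $(\sph,L)$ permutes the copies of the exterior of $J$. After composition with an element of $H$, it preserves the copy at $u$. By the choice of $J$, it then preserves the orientations of $\sph$ and of the meridian of $J$. This meridian has linking numbers $1$ and $2$ with the components of $L$, so the diffeomorphism acts trivially on the oriented components. Thus $L$ realizes $H$.

Suppose next that $H$ preserves each component and contains, say, $\rho_3$. There are five such groups. Four are realized by split unions of a positively amphicheiral knot and a different negatively amphicheiral knot, each invertible or not. Hyperbolic knots of all these types exist \cite{HTW}. The fifth group is $\langle\rho_2,\rho_3\rangle$. It is realized by the Hopf link with a figure-eight knot tied in one component.

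In the remaining case, $H$ contains both $\rho_2$ and $\rho_3$, and exchanges the components. Write $\sgn$ for the sign of the permutation. Then $H$ is the whole group, the kernel of $\varepsilon s_1s_2$, or the kernel of $\varepsilon s_1s_2\sgn$. The first two are realized by the unlink and the Hopf link.

For the third, recall that the symmetries of the Borromean rings induce exactly the $48$ elements that preserve the triple linking number. These are the elements with $s_1s_2s_3\sgn=1$. Splice along the third ring the exterior of a positively amphicheiral, non-invertible hyperbolic knot. The longitude of this knot is the meridian of the ring. So a symmetry preserving the ring extends if and only if $\varepsilon s_3=1$. The resulting Bing double realizes the kernel of $\varepsilon s_1s_2\sgn$. \qed

\end{document}
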